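\documentclass{amsart}
\usepackage{a4,amssymb,amsmath}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ha}{\mathcal{H}^{\alpha}}
\newcommand{\lone}{\mathcal{L}^{1}}
\newcommand{\ld}{\underline{D}_{\alpha}}
\newcommand{\cb}{\overline B}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title[Densities in dimension close to one]{Densities of sets of dimension close to one in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In an arbitrary metric space, we consider sets of finite $\alpha$-dimensional Hausdorff measure, with $\alpha$ slightly larger than one. We prove that in these dimensions balls cannot all be \textit{isodiametric}, and we determine the largest possible lower density up to an exponentially small error. It equals $2^{1-\alpha}$ plus a term that lies between $e^{-C/(\alpha-1)}$ and $e^{-c/(\alpha-1)}$. In particular the Hausdorff density conjecture, which is false in dimension two, holds in every metric space for all $\alpha$ up to an explicit $\alpha_0>1$. It also follows that the snowflaked line, whose density is $2^{1-\alpha}$, is extremal to every order in $\alpha-1$ without being extremal.
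\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A subset of $\R^n$ with positive and finite $\alpha$-dimensional Hausdorff measure can have density one almost everywhere only if $\alpha$ is an integer and the set is rectifiable. This classical theorem is due to Besicovitch~\cite{besicovitch}, Marstrand~\cite{marstrand54,marstrand61,marstrand64} and Mattila~\cite{mattila}, and was later extended to general measures by Preiss~\cite{preiss}. The \textit{Hausdorff density conjecture} asserts that the same conclusion holds in every metric space, see~\cite{juliamerlo,bate}. We study it here when $\alpha$ is slightly larger than one.
\smallskip

The lower density of a metric space $E$ at a point $x$ is
\begin{equation*}
\ld(E,x)=\liminf_{r\downarrow 0}\frac{\ha(\cb(x,r))}{(2r)^\alpha}~,
\end{equation*}
see Section~\ref{sec:prelim} for our conventions. We define the density constant $\sigma(\alpha)$ as the smallest number such that
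\begin{equation*}
\ld(E,x)\leq \sigma(\alpha)\quad\text{for $\ha$-a.e. } x\in E
\end{equation*}
for every metric space $E$ with $\ha(E)<+\infty$. One always has $\sigma(\alpha)\leq 1$. For non integer $\alpha$, the inequality $\sigma(\alpha)<1$ is a quantitative form of the conjecture.
\smallskip

Let us review what is known. The conjecture is true for $\alpha<1$ by an argument of Marstrand, and for $\alpha=1$ by a theorem of Preiss and Ti\v ser~\cite{preisstiser}, see also~\cite{dlgmv}. Its converse was proved by Kirchheim~\cite{kirchheim}. For $\alpha>1$ there are positive results in particular ambient spaces, by Lorent~\cite{lorent} for surfaces in $\ell_\infty^3$, by Julia and Merlo~\cite{juliamerlo} in homogeneous groups with a smooth-box norm, and by Wilson~\cite{wilson} in strictly convex spaces of finite dimension. On the other hand, Bate~\cite{bate} has shown that the conjecture fails for $\alpha=2$, and hence for all larger integers. We know of no earlier positive result that holds in all metric spaces for some $\alpha>1$.
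\smallskip

The basic example is the snowflaked line $(\R,|s-t|^{1/\alpha})$ with $\alpha>1$. Its density exists everywhere and equals $2^{1-\alpha}$. Thus the mere existence of the density says nothing about $\alpha$. Moreover $\sigma(\alpha)\to1$ as $\alpha\downarrow1$, so the density gap that Preiss and Ti\v ser found between rectifiable and unrectifiable sets does not persist above dimension one, and one cannot conclude by continuity from $\alpha=1$.
\smallskip

Our main result is the behaviour of $\sigma$ to the right of $1$, to all orders. Set $\alpha_0=1+10^{-6}$. We prove that
\begin{equation}\label{e:main}
\exp\Big(-\frac{15}{\alpha-1}\Big)\leq \sigma(\alpha)-2^{1-\alpha}\leq 10^3\exp\Big(-\frac{10^{-4}}{\alpha-1}\Big)
\end{equation}
for $1<\alpha\leq\alpha_0$, see Theorem~\ref{thm:upper} and Theorem~\ref{thm:lower}. The upper bound gives $\sigma(\alpha)<1$. Consequently the Hausdorff density conjecture holds in every metric space for all $0<\alpha\leq\alpha_0$, see Corollary~\ref{cor:conjecture}. The lower bound shows that the exponential term cannot be removed.
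\smallskip

We follow the point of view of Rigot~\cite{rigot} and of Leonardi, Rigot and Vittone~\cite{lrv}, where Hausdorff measure is computed from the \textit{isodiametric problem}, that is, from the sets of largest measure among those with a given diameter. Density one means that, after blow-up, all balls solve this problem. To exclude it one has to produce a competitor that does better than a ball. In the Heisenberg group the competitor of~\cite{lrv} is obtained by enlarging the ball without changing its diameter. A general metric space may leave no room for this, and we cut the ball instead. We show that in dimension close to one some ball of radius $r$ is the union of two sets whose diameters exceed $r$ by an exponentially small fraction of $r$, see Theorem~\ref{thm:cut}. Since $2r^\alpha<(2r)^\alpha$, one of these two sets does better than the ball.
\smallskip

The difficulty lies in the precision that is required. The gain from cutting is only of order $\alpha-1$. A typical estimate for the distance between the space and a line has the same order, and would cancel this gain. We therefore discretize a path at an exponentially small scale, and use maximal inequalities to select a center and a radius for which the path neither turns back nor branches near the center and near the two ends of the ball.
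\smallskip

The lower bound in~\eqref{e:main} comes from a translation invariant distance on $\R$ that does turn back everywhere, by an exponentially small amount. As in~\cite{lrv}, its balls are not convex while the efficient sets for the isodiametric problem are. See Lemma~\ref{lem:isoline}.
\smallskip

We do not settle the conjecture in the whole interval $1<\alpha<2$. The value of $\alpha_0$ could be improved by a more careful count, but the method needs the space to be close to a line. We leave open the range $\alpha_0<\alpha<2$.
\smallskip

The plan is the following. Section~\ref{sec:prelim} contains the notation, the blow-up argument and two elementary lemmas. In Section~\ref{sec:upper} we prove the cutting theorem and deduce the upper bound in~\eqref{e:main}. The distance giving the lower bound is studied in Section~\ref{sec:lower}.

\section{Notations and preliminary results}
\label{sec:prelim}

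\subsection{Hausdorff measures and densities}

In a metric space we write $B(x,r)$ for open balls and $\cb(x,r)$ for closed balls. The space is \textit{proper} if its closed balls are compact. Measures are Borel regular outer measures. For $\alpha>0$ we set
\begin{equation*}
\ha(F)=\lim_{\delta\downarrow0}\,\inf\Big\{\sum_i(\diam F_i)^\alpha~;~F\subset\bigcup_i F_i~,~\diam F_i\leq\delta\Big\}~.
\end{equation*}
The Hausdorff measure of a set does not depend on the metric space that contains it, so we may regard the set itself as the ambient space.
\smallskip

We need two classical density theorems, see~\cite[2.10.17--2.10.19]{federer}. Let $E$ be a metric space with $\ha(E)<+\infty$. For $\ha$-a.e. $x\in E$,
\begin{equation}\label{e:federer1}
\lim_{\delta\downarrow0}\,\sup\Big\{\frac{\ha(S)}{(\diam S)^\alpha}~;~x\in S\subset E~,~0<\diam S<\delta\Big\}\leq1~.
\end{equation}
If $F\subset E$ is closed, then for $\ha$-a.e. $x\in F$,
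\begin{equation}\label{e:federer2}
\lim_{r\downarrow0}r^{-\alpha}\,\ha(\cb(x,r)\setminus F)=0~.
\end{equation}

\subsection{Blow-ups}

Let $\alpha,\theta>0$. By an \textit{$(\alpha,\theta)$-space} we mean a nonempty proper metric space $(X,d)$ with a measure $\mu$ such that
\begin{align}
\mu(F)&\leq(\diam F)^\alpha &&\text{for all } F\subset X~,\label{e:iso}\\
\mu(\cb(x,r))&\geq\theta\,(2r)^\alpha &&\text{for all } x\in X \text{ and } r>0~.\label{e:ball}
\end{align}
Letting the radius increase to $r$, one sees that~\eqref{e:ball} also holds for open balls. Such a space is unbounded. Replacing $d$ and $\mu$ by $\lambda d$ and $\lambda^\alpha\mu$, with $\lambda>0$, gives another $(\alpha,\theta)$-space. The case $\theta=1$ is the one where all balls are isodiametric.
\smallskip

The next statement is a standard use of tangent spaces, compare~\cite{preiss,batetangent}. We give the proof in the form that we need.

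\begin{prop}\label{prop:blowup}
If $0<\theta<\sigma(\alpha)$, then there exists an $(\alpha,\theta)$-space.
\end{prop}

\begin{proof}
There is a metric space $(E,d)$ with $\ha(E)<+\infty$ in which $\ld(E,\cdot)>\theta$ on a set of positive measure. Hence, for some $r_0>0$, the closed set
\begin{equation*}
F=\{x\in E~;~\ha(\cb(x,r))\geq\theta(2r)^\alpha\text{ for all }0<r\leq r_0\}
\end{equation*}
has positive measure. Let $k\geq1$ be an integer. By~\eqref{e:federer1} there is $r_k\in(0,r_0]$ such that
\begin{equation*}
F_k=\{x\in F~;~\ha(S)\leq(1+\tfrac1k)(\diam S)^\alpha\text{ whenever }x\in S,\ \diam S<r_k\}
\end{equation*}
has positive measure. The set $F_k$ is closed, because adding to $S$ a point close to $x$ changes its diameter only slightly. By~\eqref{e:federer2} we can choose $o_k\in F_k$ and $s_k>0$ such that
\begin{equation*}
4ks_k<r_k\quad\text{and}\quad \ha(\cb(o_k,2ks_k)\setminus F_k)\leq k^{-1-\alpha}s_k^\alpha~.
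\end{equation*}

We equip $X_k=F_k\cap\cb(o_k,2ks_k)$ with the distance $d/s_k$ and with the restriction $\mu_k$ of $(1+\frac1k)^{-1}s_k^{-\alpha}\ha$. Then $\mu_k$ satisfies~\eqref{e:iso}. With respect to the rescaled distance we also have
\begin{equation}\label{e:ballk}
\mu_k(\cb(x,r))\geq\frac{\theta-1/k}{1+1/k}\,(2r)^\alpha\quad\text{for } x\in\cb(o_k,k)\text{ and }\tfrac1k\leq r\leq k~.
\end{equation}
For fixed $R,\delta>0$ and all large $k$, these two inequalities bound the cardinality of a $\delta$-separated subset of $\cb(o_k,R)$ independently of $k$. By Gromov's compactness theorem (see~\cite[Section~8.1]{bbi}) a subsequence of $(X_k,o_k)$ converges in the pointed Gromov--Hausdorff sense to a proper space $(X,o)$. Thus there are $R_k\to+\infty$, $\delta_k\to0$ and Borel maps $\vp_k:\cb(o_k,R_k)\to X$ with $\vp_k(o_k)=o$, which change distances by at most $\delta_k$, and such that each $x\in X$ is the limit of a sequence $\vp_k(x_k)$. The images of the measures $\mu_k$ under $\vp_k$ are locally uniformly bounded. Along a further subsequence they converge weakly to a Radon measure $\mu$.
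\smallskip

Let $A\subset X$ be bounded and let $O$ be its open $\delta$-neighbourhood. Then
\begin{equation*}
\mu(A)\leq\liminf_k\mu_k(\vp_k^{-1}(O))\leq(\diam A+2\delta)^\alpha~,
\end{equation*}
which gives~\eqref{e:iso}. If $\vp_k(x_k)\to x$ and $0<s<r$, then $\vp_k(\cb(x_k,s))\subset\cb(x,r)$ for large $k$. Since $\cb(x,r)$ is compact, \eqref{e:ballk} yields $\mu(\cb(x,r))\geq\theta(2s)^\alpha$. Letting $s\uparrow r$ we obtain~\eqref{e:ball}.
\end{proof}

\subsection{Two elementary lemmas}

The first one is Besicovitch's circle pair argument~\cite{besicovitch}, see also~\cite{preisstiser}.

\begin{lem}\label{lem:path}
If $2\theta>(3/2)^\alpha$, then every $(\alpha,\theta)$-space is path connected.
\end{lem}

\begin{proof}
By assumption there is $\kappa\in(0,1)$ such that $2\theta(2\kappa)^\alpha>(1+2\kappa)^\alpha$. Let $x\neq y$ and $\delta=d(x,y)$. The union of $\cb(x,\kappa\delta)$ and $\cb(y,\kappa\delta)$ has diameter at most $(1+2\kappa)\delta$. By~\eqref{e:iso} and~\eqref{e:ball} these balls cannot be disjoint, so some point lies within $\kappa\delta$ of both $x$ and $y$. Iterating, we define a map $\gamma$ on the dyadic rationals of $[0,1]$ with $\gamma(0)=x$, $\gamma(1)=y$ and
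\begin{equation*}
d\big(\gamma(j2^{-m}),\gamma((j+1)2^{-m})\big)\leq\kappa^m\delta\quad\text{for all } m\geq0,\ 0\leq j<2^m.
\end{equation*}
This map is uniformly continuous, and it extends to a path since the space is complete.
\end{proof}

\begin{rmk}\label{rmk:belowone}
For $\alpha<1$ we recover the known inequality $\sigma(\alpha)\leq\frac12(3/2)^\alpha<1$. Indeed, otherwise there would be a path connected $(\alpha,\theta)$-space. Given a point $x$ and an integer $N\geq1$, it contains points at distances $1/N,2/N,\dots,1$ from $x$. The open balls of radius $1/(2N)$ around them are disjoint, so that $\theta N^{1-\alpha}\leq3^\alpha$. This is false for large $N$.
\end{rmk}

The second one is the discrete form of F.~Riesz's rising sun inequality.

\begin{lem}\label{lem:riesz}
Let $\vp:\Z\to[0,T]$ be nondecreasing. There are at most $4T$ integers $j$ such that $|\vp(j+c)-\vp(j)|>|c|/2$ for some $c\in\Z$.
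\end{lem}

\begin{proof}
Consider a finite set of integers $j$ for which the inequality holds with some $c=c_j>0$. Take its smallest element $j$, delete the elements that belong to $[j,j+c_j)$, and repeat. The intervals obtained in this way are disjoint and cover the set. The increments of $\vp$ over them add up to at most $T$, so their total length is at most $2T$. The integers for which the inequality holds with some $c<0$ are counted in the same way.
\end{proof}

\section{Isodiametric problem in dimension close to one}
\label{sec:upper}

In this section we fix $1<\alpha\leq\alpha_0=1+10^{-6}$ and we set
\begin{equation*}
\eta=\alpha-1~,\qquad L=\exp(10^{-4}/\eta)~,\qquad \eps=2\cdot10^{-4}~.
\end{equation*}
Note that $L\geq e^{100}$. The main step towards the upper bound in~\eqref{e:main} is the following result.

\begin{thm}\label{thm:cut}
Let $X$ be an $(\alpha,\theta)$-space with $\theta\geq2^{1-\alpha}$. There is a closed ball in $X$, of some radius $r>0$, which is the union of two sets of diameter at most $(1+500/L)\,r$.
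\end{thm}

The proof is divided into four lemmas. We fix such a space $X$. All that we shall use about $\mu$ is~\eqref{e:iso} and the inequality
\begin{equation}\label{e:mass}
\mu(B(x,r))\geq2r^\alpha~.
\end{equation}

By Lemma~\ref{lem:path} there is a nonconstant path in $X$. We restrict it to the interval between two parameters at which its diameter is attained. Since Theorem~\ref{thm:cut} is invariant under rescaling, we may then assume that we have a path $\gamma:[0,1]\to X$ with
\begin{equation}\label{e:diametral}
d(\gamma(0),\gamma(1))=\diam\gamma([0,1])=L~.
\end{equation}

We discretize $\gamma$ with steps of length one. Put $t_0=0$ and $x_0=\gamma(0)$. As long as $d(x_k,\gamma(1))>1$, put
\begin{equation*}
t_{k+1}=\max\{t\in[0,1]~;~d(\gamma(t),x_k)\leq1\}\quad\text{and}\quad x_{k+1}=\gamma(t_{k+1})~.
\end{equation*}
Then $t_{k+1}>t_k$, and
\begin{equation}\label{e:chain}
d(x_k,x_{k+1})=1~,\qquad d(x_k,x_l)\geq1\quad\text{for }k\neq l~.
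\end{equation}
By compactness the construction stops at a point $x_n$ with $d(x_n,\gamma(1))\leq1$. Hence
\begin{equation}\label{e:nlarge}
n\geq d(x_0,x_n)\geq L-1~.
\end{equation}
We set $m=\lfloor n/2\rfloor$ and
\begin{equation*}
V=\bigcup_{k=0}^nB(x_k,1/2)~,\qquad W=\cb(x_m,n/2+1)~,\qquad\Omega=\cb(x_m,n/4)~.
\end{equation*}
By~\eqref{e:chain} we have $V\subset W$. The balls that make up $V$ are disjoint, and each of them has measure at least $2^{-\eta}$ by~\eqref{e:mass}.
\smallskip

The first lemma says that the chain $(x_k)$ is almost geodesic and carries almost all the measure around it.

\begin{lem}\label{lem:chain}
We have $n-d(x_0,x_n)\leq\eps n$ and $\mu(W\setminus V)\leq\eps n$.
\end{lem}

\begin{proof}
Set $\lambda=(4L)^\eta$. We have $\lambda=\exp(10^{-4}+\eta\log4)\leq1+1.1\cdot10^{-4}$. By~\eqref{e:diametral}, $\diam V\leq L+1$. Therefore~\eqref{e:iso} gives
\begin{equation*}
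n+1\leq2^\eta\mu(V)\leq2^\eta(L+1)^\alpha\leq\lambda(L+1)~.
\end{equation*}
In particular $n+2\leq2L$. Using~\eqref{e:nlarge} we get
\begin{equation*}
n-d(x_0,x_n)\leq(\lambda-1)(L+1)+1\leq(\lambda-1)(n+2)+1\leq\eps n~.
\end{equation*}
Since $\diam W\leq n+2$, we also get
\begin{equation*}
\mu(W\setminus V)\leq(n+2)^\alpha-2^{-\eta}(n+1)\leq\lambda(n+2)-(1-\eta)(n+1)\leq\eps n~.\qedhere
\end{equation*}
\end{proof}

Next we control the points that are away from the chain. For $p\in X$ we set
\begin{equation*}
\rho(p)=\min_{0\leq k\leq n}d(p,x_k)
\end{equation*}
and we choose an index $\nu(p)$ at which the minimum is attained. We say that an index $i\in\{0,\dots,n\}$ is \textit{thin} if
\begin{equation*}
\rho(p)\leq2+\tfrac19\,d(p,x_i)\quad\text{for all }p\in\Omega~.
\end{equation*}
Since $d(p,x_i)\leq\rho(p)+|\nu(p)-i|$, a thin index satisfies the cone condition
\begin{equation}\label{e:cone}
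\rho(p)\leq\tfrac94+\tfrac18\,|\nu(p)-i|\quad\text{for all }p\in\Omega~.
\end{equation}

\begin{lem}\label{lem:thin}
At most $40\eps n$ indices are not thin.
\end{lem}

\begin{proof}
For each index $i$ that is not thin, choose $p_i\in\Omega$ such that $\rho_i=\rho(p_i)$ satisfies $\rho_i>2$ and $d(p_i,x_i)<9\rho_i$. By Vitali's covering lemma there is a set $I$ of such indices for which the balls $\cb(p_i,9\rho_i)$, $i\in I$, are disjoint, while the balls $\cb(p_i,27\rho_i)$, $i\in I$, contain all the points $x_k$ whose index is not thin.
\smallskip

The balls $B(p_i,\rho_i-1/2)$, $i\in I$, are disjoint and do not meet $V$. They lie in $W$, because $\rho_i\leq d(p_i,x_m)\leq n/4$. As $\rho_i-1/2\geq3\rho_i/4$, inequality~\eqref{e:mass} and Lemma~\ref{lem:chain} give
\begin{equation*}
2\,(3/4)^\alpha\sum_{i\in I}\rho_i^\alpha\leq\eps n~.
\end{equation*}
The balls $B(x_k,1/2)$ with $x_k\in\cb(p_i,27\rho_i)$ are contained in a set of diameter at most $55\rho_i$. By~\eqref{e:iso} there are at most $2^\eta(55\rho_i)^\alpha$ of them. Summing over $I$, the number of indices that are not thin is at most
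\begin{equation*}
\frac{110}{3}\Big(\frac{440}{3}\Big)^{\eta}\eps n\leq40\eps n~.\qedhere
\end{equation*}
\end{proof}

We now control the places where the chain turns back. For $0\leq i,j\leq n$ we define the defect
\begin{equation*}
e(i,j)=\begin{cases}
j-i-d(x_i,x_j)&\text{if }i<j~,\\
0&\text{if }i\geq j~.
\end{cases}
\end{equation*}
We extend $e$ to $\Z^2$ by replacing each argument with the nearest element of $\{0,\dots,n\}$. By~\eqref{e:chain} and the triangle inequality, $e$ is nonincreasing in the first variable and nondecreasing in the second one. Hence Lemma~\ref{lem:chain} implies that
\begin{equation}\label{e:defect}
0\leq e(i,j)\leq e(0,n)\leq\eps n~.
\end{equation}
We say that a pair $(i,j)$ with $0\leq i<j\leq n$ is \textit{good} if
\begin{equation}\label{e:good}
|e(i-c,j+c)-e(i,j)|\leq|c|/2\quad\text{for all }c\in\Z~,
\end{equation}
and that it is \textit{bad} otherwise.

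\begin{lem}\label{lem:select}
There are thin indices $k<i<j$ and a radius $r\geq n/16$ such that the pairs $(k,i)$ and $(i,j)$ are good, $\cb(x_i,r)\subset\Omega$, and
\begin{equation*}
|d(x_i,x_j)-r|\leq1/2~,\qquad|d(x_i,x_k)-r|\leq1/2~.
\end{equation*}
\end{lem}

\begin{proof}
For a fixed integer $s$, the function $j\mapsto e(s-j,j)$ is nondecreasing on $\Z$. By~\eqref{e:defect} and Lemma~\ref{lem:riesz}, at most $4\eps n$ pairs with $i+j=s$ are bad. So there are at most $8\eps n^2$ bad pairs in all.
\smallskip

At least $n/4-1$ indices satisfy $|i-m|\leq n/8$. By Lemma~\ref{lem:thin} at least $n/5$ of them are thin. Each pair has two entries, so one of these thin indices is an entry of at most $80\eps n$ bad pairs. We fix such an index $i$.
\smallskip

Call an index $l\neq i$ \textit{excluded} if it is not thin or if it forms a bad pair with $i$. At most $120\eps n<n/16$ indices are excluded. The closed intervals of length one centered at the numbers $d(x_i,x_l)$, with $l$ excluded, therefore do not cover $[n/16,n/8]$. We choose $r\in[n/16,n/8]$ outside all of them. Since $d(x_i,x_m)\leq n/8$, we have $\cb(x_i,r)\subset\Omega$.
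\smallskip

By~\eqref{e:defect}, both $d(x_i,x_0)$ and $d(x_i,x_n)$ are at least $n/4$. The function $l\mapsto d(x_i,x_l)$ vanishes at $i$ and changes by at most $1$ at each step. It thus comes within $1/2$ of $r$ at some $j>i$ and at some $k<i$. By the choice of $r$, neither $j$ nor $k$ is excluded.
\end{proof}

With $k$, $i$, $j$ and $r$ as in Lemma~\ref{lem:select}, we cut the ball $\cb(x_i,r)$ into
\begin{equation*}
A^+=\{p\in\cb(x_i,r)~;~\nu(p)\geq i\}\quad\text{and}\quad A^-=\{p\in\cb(x_i,r)~;~\nu(p)\leq i\}~.
\end{equation*}

\begin{lem}\label{lem:halves}
We have $\diam A^\pm\leq r+27$.
\end{lem}

\begin{proof}
We consider $A^+$. The proof for $A^-$ is the same after reversing the order of the indices, with $k$ in place of $j$. Set $D=d(x_i,x_j)$ and
\begin{equation*}
A_0=\{p\in A^+~;~\nu(p)\leq j\}\cup\{x_j\}~.
\end{equation*}

\textit{Claim $1$.} $\diam A_0\leq r+5$.
\smallskip

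Let $p,q\in A_0$ with $\nu(p)\leq\nu(q)$. Write $\nu(p)=i+a$ and $\nu(q)=j-b$, where $a,b\geq0$, and set $c=\max(a,b)$. The monotonicity of $e$ and~\eqref{e:good} give
\begin{equation*}
e(i+a,j-b)\geq e(i+c,j-c)\geq e(i,j)-c/2~.
\end{equation*}
It follows that
\begin{equation*}
\begin{split}
d(x_{i+a},x_{j-b})&=j-i-a-b-e(i+a,j-b)\\
&\leq D-a-b+c/2\leq D-(a+b)/2~.
\end{split}
\end{equation*}
We apply~\eqref{e:cone} to $p$ at the thin index $i$, and to $q$ at the thin index $j$. It holds trivially for the point $x_j$, since $\rho(x_j)=0$. We obtain
\begin{equation*}
d(p,q)\leq D-\frac{a+b}{2}+\frac92+\frac{a+b}{8}\leq D+\frac92\leq r+5~.
\end{equation*}

\textit{Claim $2$.} If $p\in A^+\setminus A_0$, then $d(p,x_j)<11$.
\smallskip

Write $\nu(p)=j+b$ with $b\geq1$. We have $e(i,j+b)\leq e(i-b,j+b)\leq e(i,j)+b/2$, and so
\begin{equation*}
d(x_i,x_{j+b})=D+b-\big(e(i,j+b)-e(i,j)\big)\geq D+b/2~.
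\end{equation*}
On the other hand, by~\eqref{e:cone} at the index $j$,
\begin{equation*}
d(x_i,x_{j+b})\leq r+\rho(p)\leq D+\tfrac12+\tfrac94+\tfrac b8~.
\end{equation*}
Comparing the two inequalities we find $b\leq7$. Hence $d(p,x_j)\leq\rho(p)+b\leq\frac94+\frac78+7<11$.
\smallskip

By Claim~$2$ every point of $A^+$ is within distance $11$ of $A_0$, and the lemma follows from Claim~$1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
We have $\cb(x_i,r)=A^+\cup A^-$. By~\eqref{e:nlarge}, $r\geq n/16\geq L/17$. Therefore $27\leq500\,r/L$, and we conclude by Lemma~\ref{lem:halves}.
\end{proof}

We can now bound the density constant.

\begin{thm}\label{thm:upper}
For $1<\alpha\leq\alpha_0$ we have
\begin{equation*}
\sigma(\alpha)\leq2^{1-\alpha}+10^3\exp\Big(-\frac{10^{-4}}{\alpha-1}\Big)<1~.
\end{equation*}
\end{thm}

\begin{proof}
Suppose that $2^{1-\alpha}\leq\theta<\sigma(\alpha)$. Proposition~\ref{prop:blowup} provides an $(\alpha,\theta)$-space. We apply~\eqref{e:ball} to the ball given by Theorem~\ref{thm:cut}, and~\eqref{e:iso} to its two pieces. This gives
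\begin{equation*}
\theta\,(2r)^\alpha\leq2\,(1+500/L)^\alpha\,r^\alpha~.
\end{equation*}
Since $(1+u)^\alpha\leq1+2u$ for $0\leq u\leq1$, we get $\theta\leq2^{1-\alpha}+10^3/L$. This proves the first inequality.
\smallskip

For the second one, set $t=10^{-4}/\eta\geq100$. Then $te^{-t}<5\cdot10^{-8}$, that is, $10^3e^{-t}<\eta/2$. Moreover $\eta/2\leq1-2^{-\eta}$.
\end{proof}

\begin{cor}\label{cor:conjecture}
Let $0<\alpha\leq\alpha_0$. Let $E$ be a subset of a metric space with $0<\ha(E)<+\infty$ and with density one at $\ha$-a.e. point. Then $\alpha=1$ and $E$ is $1$-rectifiable.
\end{cor}

\begin{proof}
Remark~\ref{rmk:belowone} excludes $\alpha<1$, and Theorem~\ref{thm:upper} excludes $1<\alpha\leq\alpha_0$. For $\alpha=1$ we use the theorem of Preiss and Ti\v ser~\cite{preisstiser}: in any metric space, a set of finite $\mathcal H^1$-measure whose lower density exceeds $3/4$ almost everywhere is $1$-rectifiable.
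\end{proof}

\section{Isodiametric problem for an oscillating distance on the line}
\label{sec:lower}

In this section we prove the lower bound in~\eqref{e:main}. We add a small and fast oscillation to the snowflaked distance on $\R$. A set of given diameter has to stop at the first peak of the oscillation that is too high. A ball also contains the troughs that come after this peak, and so it gains measure.
\smallskip

We fix $1<\alpha\leq2$ and we set
\begin{equation*}
\beta=\frac1\alpha~,\qquad v_0=200^{-1/(1-\beta)}~,\qquad\delta=\frac{(1-\beta)\,v_0}{2}~,\qquad P=\frac{\delta}{50}~.
\end{equation*}
Note that $\delta<10^{-4}$. Let $z(s)=2\dist(s,\Z)$, which is a $2$-Lipschitz periodic function with values in $[0,1]$. We define $N(0)=0$ and
\begin{equation*}
N(t)=|t|^\beta\,g(|t|)\quad\text{for }t\neq0~,\qquad\text{where}\quad g(t)=1-\delta\,z\Big(\frac{\log t}{P}\Big)~.
\end{equation*}
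The function $N$ is continuous, and
\begin{equation}\label{e:compare}
(1-\delta)|t|^\beta\leq N(t)\leq|t|^\beta~.
\end{equation}

\begin{prop}\label{prop:distance}
The formula $d(s,t)=N(s-t)$ defines a distance on $\R$.
\end{prop}

\begin{proof}
The differences between three distinct real numbers are $s$, $t$ and $s+t$ for some $0<s\leq t$. By~\eqref{e:compare} we have $N(s)\leq N(t)+N(s+t)$. The other two triangle inequalities amount to
\begin{equation}\label{e:triangle}
|N(t+s)-N(t)|\leq N(s)~.
\end{equation}
Set $v=s/t\in(0,1]$. The function $g$ takes its values in $[1-\delta,1]$ and is $100$-Lipschitz as a function of $\log t$. Hence
\begin{equation*}
\begin{split}
|N(t+s)-N(t)|&\leq\big((t+s)^\beta-t^\beta\big)+t^\beta\,|g(t+s)-g(t)|\\
&\leq t^\beta\big(\beta v+\min(\delta,100v)\big)~.
\end{split}
\end{equation*}
In view of~\eqref{e:compare}, inequality~\eqref{e:triangle} will follow from
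\begin{equation*}
\beta v+\min(\delta,100v)\leq(1-\delta)\,v^\beta~.
\end{equation*}
If $v\leq v_0$, then $v^\beta\geq200v$ and the right-hand side is at least $101v$. If $v\geq v_0$, we use $v^\beta\geq v$ and $\delta\leq(1-\beta)/2$ to get
\begin{equation*}
(1-\delta)\,v^\beta-\beta v\geq(1-\beta-\delta)\,v\geq\frac{(1-\beta)\,v_0}{2}=\delta~.\qedhere
\end{equation*}
\end{proof}

From now on balls, diameters and $\ha$ refer to $d$, which induces the usual topology. We write $\lone$ for the Lebesgue measure. An interval of length $\ell$ has diameter at most $\ell^\beta$ by~\eqref{e:compare}. The next lemma shows that intervals solve the isodiametric problem up to the factor $e^P$.

\begin{lem}\label{lem:isoline}
For every $F\subset\R$ we have $\lone(F)\leq e^P(\diam F)^\alpha$. Consequently
\begin{equation*}
e^{-P}\lone\leq\ha\leq\lone~.
\end{equation*}
\end{lem}

\begin{proof}
We may assume that $F$ is closed and that $D=\diam F$ is positive and finite. Let $\tau$ be the smallest number such that $\tau>D^\alpha$ and $\log\tau\in P\Z$. Then $\tau\leq e^PD^\alpha$ and $N(\tau)=\tau^\beta>D$. So no two points of $F$ differ by $\tau$. By~\eqref{e:compare}, any two points of $F$ differ by at most $(1-\delta)^{-\alpha}D^\alpha<2\tau$. It follows that the projection from $F$ to $\R/\tau\Z$ is injective, and thus $\lone(F)\leq\tau$.
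\smallskip

Applying this inequality to the members of a covering gives $\lone\leq e^P\ha$. Coverings by short intervals give $\ha\leq\lone$.
\end{proof}

\begin{lem}\label{lem:ballline}
For all $x\in\R$ and $r>0$ we have $\lone(\cb(x,r))\geq2\,(1+\delta/4)\,r^\alpha$.
\end{lem}

\begin{proof}
We may take $x=0$. The ball is symmetric and contains $[0,r^\alpha]$. It also contains the set
\begin{equation*}
T=\Big\{t\in[r^\alpha,e^{\delta/2}r^\alpha]~;~z\Big(\frac{\log t}{P}\Big)\geq\frac12\Big\}~,
\end{equation*}
because $N(t)\leq r\,e^{\delta/2}(1-\delta/2)\leq r$ for $t\in T$. As $t$ runs through $[r^\alpha,e^{\delta/2}r^\alpha]$, the variable $(\log t)/P$ runs through exactly $25$ periods of $z$. Hence the set $\log T$ has measure $\delta/4$, and $\lone(T)\geq r^\alpha\delta/4$.
\end{proof}

\begin{thm}\label{thm:lower}
For $1<\alpha\leq2$ we have
\begin{equation*}
\sigma(\alpha)\geq2^{1-\alpha}+\exp\Big(-\frac{15}{\alpha-1}\Big)~.
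\end{equation*}
\end{thm}

\begin{proof}
Let $E$ be the interval $[0,1]$ with the distance $d$. By Lemma~\ref{lem:isoline} it has positive and finite $\ha$-measure. By Lemma~\ref{lem:isoline} and Lemma~\ref{lem:ballline}, at every $x\in(0,1)$,
\begin{equation*}
\ld(E,x)\geq2^{1-\alpha}\,e^{-\delta/50}\,(1+\delta/4)\geq2^{1-\alpha}\,(1+\delta/5)\geq2^{1-\alpha}+\delta/10~.
\end{equation*}
With $\eta=\alpha-1\in(0,1]$ we have $1-\beta=\eta/\alpha$, and therefore
\begin{equation*}
\frac{\delta}{10}=\frac{\eta}{20\alpha}\,200^{-\alpha/\eta}\geq\frac{\eta}{40}\,e^{-11/\eta}\geq e^{-15/\eta}~.
\end{equation*}
In the last step we used that $\eta\,e^{4/\eta}\geq e^4>40$ on $(0,1]$.
\end{proof}

Theorem~\ref{thm:upper} and Theorem~\ref{thm:lower} together give~\eqref{e:main}. We end with two consequences.

\begin{cor}\label{cor:snowflake}
For every $k\geq1$ we have $\sigma(\alpha)=2^{1-\alpha}+O((\alpha-1)^k)$ as $\alpha\downarrow1$. In particular
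\begin{equation*}
\lim_{\alpha\downarrow1}\frac{1-\sigma(\alpha)}{\alpha-1}=\log2~.
\end{equation*}
However $\sigma(\alpha)>2^{1-\alpha}$ for every $1<\alpha\leq2$.
\end{cor}

\begin{rmk}
The snowflaked line embeds isometrically into a Hilbert space, by a theorem of Schoenberg~\cite{schoenberg}. Hence the expansion in Corollary~\ref{cor:snowflake} remains valid if $\sigma(\alpha)$ is defined by means of subsets of Hilbert spaces only.
\end{rmk}

\end{document}
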